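\documentclass[letterpaper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Adapted complex structures, convexity,\\ and optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the adapted complex structure of a complete real-analytic Riemannian manifold exists on the tangent vectors of length less than $R$, and let $k\geq\pi/2R$. We prove that every injectivity domain is convex when regarded as a subset of hyperbolic space of curvature $-k^2$, and that the cost $\log\cosh(kd)$ has nonnegative cross-curvature. There are two applications. First, on \emph{every} compact real-analytic Riemannian manifold, optimal transport for this cost is H\"older continuous as soon as $k>\pi/2R$. Second, $R$ and a lower bound on volume control the injectivity radius and all derivatives of the curvature. In the absence of collapse, the radius of the maximal Grauert tube is therefore comparable to the radius of analyticity of the metric.
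\end{abstract}

\section{Introduction}

Let $(M^n,g)$, $n\geq2$, be a complete, connected, real-analytic Riemannian manifold with distance function $d$. Write $T^RM$ for the set of tangent vectors of length less than $R$. A complex structure on $T^RM$ is \emph{adapted} if $\sigma+i\tau\mapsto\tau\dot\gamma(\sigma)$ is holomorphic for every geodesic $\gamma$. The \emph{Grauert radius} $R(M)\in[0,\infty]$ is the supremum of those $R$ for which such a structure exists.

Adapted complex structures are due to Lempert and Sz\H{o}ke \cite{LS,Sz} and to Guillemin and Stenzel \cite{GS}, who showed that $R(M)>0$ when $M$ is compact. Hall and Kirwin \cite{HK} obtained the structure by pushing the vertical polarization forward under the geodesic flow and continuing to time $i$. These constructions work for some sufficiently small $R$, and one would like to know what the number $R(M)$ says about the metric. The basic known restriction is that the sectional curvature is at least $-\pi^2/4R(M)^2$ \cite{LS}. For surfaces, Aguilar \cite{Ag} found a sequence of further inequalities along each geodesic. More is known in the rare case $R(M)=\infty$; see, for example, \cite{Chen,Song}.

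In this paper we show that a tube of finite radius imposes an exact global convexity on $M$. The polarizations of Hall and Kirwin depend holomorphically on a time $t$ in the strip $|\im t|<R$. For $k=\pi/2R$, the substitution $s=\tanh kt$ takes the upper half of this strip onto a half-plane. Made along all geodesics through a point at once, the same substitution is the passage from normal coordinates to Beltrami--Klein coordinates on hyperbolic space. A Paley--Wiener argument then turns positivity along the lines through the origin into convexity along all lines. The model for this step is G\aa rding's theorem on hyperbolic polynomials \cite{Ga}.

Our main application concerns optimal transport. Its regularity theory rests on the curvature condition of Ma, Trudinger and Wang \cite{MTW}, which Loeper \cite{Lo1} showed to be necessary for the continuity of optimal maps. For the cost $d^2$, continuity forces nonnegative sectional curvature, and so it fails for every metric on most manifolds. It is known for round spheres and some closely related spaces \cite{Lo2,KM2,FRV}. Lee and Li \cite{LL} found that other functions of the distance, among them $\log\cosh d$, satisfy the Ma--Trudinger--Wang condition in constant negative curvature. We prove that optimal maps for $\log\cosh(kd)$ are H\"older continuous on every compact real-analytic Riemannian manifold, across the cut locus, once $k>\pi/2R(M)$. We know of no earlier regularity theorem of this kind that is free of assumptions on curvature and topology. We do not address higher regularity of the maps.

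The second application concerns $R(M)$ itself. Round spheres of all sizes have infinite Grauert radius, so no upper curvature bound can follow from $R(M)$ alone. We show that collapse of volume is the only obstruction. This gives a two-sided estimate for $R(M)$ and a compactness theorem.

\section{Main results}\label{sec:main}

Fix $k>0$ and set
\[
c(x,y)=\log\cosh\bigl(k\,d(x,y)\bigr),\qquad \ell(p)=-\tfrac12\log(1-|p|^2).
\]
Define a real-analytic map $E_x$ from the open unit ball of $T_xM$ to $M$ by
\[
E_x(\tanh(kt)\,v)=\exp_x(tv),\qquad |v|=1 .
\]
We think of the ball as the Beltrami--Klein model of hyperbolic space of curvature $-k^2$, in which geodesics are straight. Let $\Omega_x$, respectively $I_x$, be the set of points $\tanh(kt)v$ with $t\geq0$ less than the first conjugate time, respectively the cut time, in the direction $v$. These are open sets, and $I_x\subset\Omega_x$. The closure $\bar I_x$ of $I_x$ in the ball corresponds to the minimizing geodesics, and $c(x,E_xp)=\ell(p)$ precisely when $p\in\bar I_x$.

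If $p\in\Omega_x$, the corresponding geodesic from $x$ to $y=E_xp$ varies analytically with its endpoints. Using its length in place of $d$, we get an analytic \emph{branch} $\tilde c$ of the cost near $(x,y)$. It satisfies $\tilde c\geq c$ and $\nabla_x\tilde c(x,y)=-kp$. Put
\[
A_x(p)=-\Hess_x\tilde c(x,y).
\]
Convexity of the functions $p\mapsto\langle A_x(p)\xi,\xi\rangle$ is the condition of \emph{nonnegative cross-curvature} of Kim and McCann \cite{KM1,KM2}. It implies the weak Ma--Trudinger--Wang condition, which asks for convexity only in directions orthogonal to $\xi$.

The following result is proved in Section \ref{sec:convex}.

\begin{theorem}[Convexity]\label{thm:convex}
Suppose that $T^RM$ has an adapted complex structure and that $k\geq\pi/2R$. Then for every $x\in M$:
\begin{enumerate}
\item The sets $\Omega_x$ and $I_x$ are convex.
\item For each $\xi\in T_xM$, the function $p\mapsto\langle A_x(p)\xi,\xi\rangle$ is convex on $\Omega_x$.
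\item For each $x'\in M$, the function $\psi_{x'}(p)=\ell(p)-c(x',E_xp)$ is convex on $\Omega_x$.
\end{enumerate}
\end{theorem}

A \emph{plan} between probability measures $\mu_0,\mu_1$ on $M$ is a measure on $M\times M$ with these marginals. It is \emph{optimal} if it minimizes the integral of $c$. In Section \ref{sec:transport} we prove the next theorem.

\begin{theorem}[Regularity of transport]\label{thm:transport}
Let $M$ be any compact, connected, real-analytic Riemannian manifold, and let $k>\pi/2R(M)$. There is $\alpha=\alpha(M,k)>0$ with the following property. If $\mu_0\leq\Lambda\vol$ and $\mu_1\geq\Lambda^{-1}\vol$ are probability measures, then the optimal plan for $\log\cosh(kd)$ is unique and is supported on the graph of a map $T:M\to M$ satisfying
\[
d(Tx_0,Tx_1)\leq C(M,k,\Lambda)\,d(x_0,x_1)^\alpha\qquad(x_0,x_1\in M).
\]
Each $x$ is joined to $Tx$ by only one minimizing geodesic. If both measures satisfy both bounds, $T$ is a bi-H\"older homeomorphism.
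\end{theorem}

Every closed smooth manifold admits a real-analytic metric, so every closed manifold carries a cost with this regularity.

\begin{remark}
The constant $\pi/2$ is sharp. A hyperbolic manifold of curvature $-1$ has $R(M)=\pi/2$. On any manifold, for $\xi\perp p$, the quadratic term of $\langle A_x(p)\xi,\xi\rangle$ at $p=0$ is a positive multiple of $\sec(p,\xi)+k^2$; see Lemma \ref{lem:pick}. So for $k<1$ even Loeper's necessary condition fails on a hyperbolic manifold.
\end{remark}

For our last results we need a measure of the regularity of $g$.

\begin{definition}
The \emph{analytic radius} $\rho(x)$ is the supremum of all $\rho\leq\inj(x)$ such that the matrix of $g$ in normal coordinates at $x$ extends holomorphically to the ball of radius $\rho$ in $\C^n$, with $\|g-I\|\leq\frac12$ there.
\end{definition}

By the Cauchy estimates, $|\nabla^j\mathrm{Rm}|(x)\leq C(n,j)\rho(x)^{-j-2}$ for all $j$.

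\begin{theorem}[Size of the tube]\label{thm:radius}
We have $R(M)\geq\inf_M\rho$. Conversely, if $0<r\leq R(M)$ and $\vol B(x,r)\geq Vr^n$, where $V>0$, then
\[
\rho(x)\geq r/C(n,V).
\]
\end{theorem}

The first assertion is elementary, and the content of the theorem is the second. It resembles Cheeger's injectivity radius estimate \cite{Ch}, but here the upper curvature bound is part of the conclusion.

\begin{corollary}[Compactness and rigidity]\label{cor:compact}
Fix positive numbers $R,D,V$.
\begin{enumerate}
\item The compact real-analytic $n$-manifolds with $R(M)\geq R$, diameter at most $D$ and volume at least $V$ form a compact family in the smooth Cheeger--Gromov topology. In particular, they have finitely many diffeomorphism types.
\item If $R$ is large enough in terms of $n,D,V$, each of these manifolds also admits a metric of infinite Grauert radius.
\item A complete manifold with $R(M)=\infty$ and Euclidean volume growth is isometric to $\R^n$.
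\end{enumerate}
\end{corollary}

The lower curvature bound of \cite{LS} already gives finiteness of diffeomorphism types for $n\geq5$ \cite{GPW}, but it gives neither the four-dimensional case nor smooth convergence. Theorem \ref{thm:radius} and its corollary are proved in Section \ref{sec:radius}.

\section{Convexity from the imaginary-time flow}\label{sec:convex}

\subsection{Jacobi fields and Pick functions}

Let $v\in T_xM$ be a unit vector, and let $K_v(t)$ be the Jacobi operator of its geodesic, written on $v^\perp$ by parallel transport. Let $Y$ and $Z$ solve $Y''+K_vY=0$ and $Z''+K_vZ=0$, with $Y(0)=Z'(0)=0$ and $Y'(0)=Z(0)=I$. The matrix $F_v=-Y^{-1}Z$ is symmetric, and constancy of the Wronskian gives
\begin{equation}\label{eq:F}
F_v'=(Y^TY)^{-1},\qquad F_v(t)=-\frac It+\frac t3K_v(0)+O(t^2).
\end{equation}
The matrix $-F_v^{-1}$ is the normal block of the matrix $f$ that describes the polarizations $P(\sigma)$ in \cite[\S3.3]{HK}.

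\begin{proposition}[Criterion]\label{prop:criterion}
The tube $T^RM$ has an adapted complex structure if and only if each $F_v$ continues holomorphically to $0<\im t<R$ with $\im F_v$ positive definite.
\end{proposition}

\begin{proof}
Necessity is proved in \cite[\S\S5--6]{LS}, by an argument that takes place along one geodesic and does not use compactness.

For sufficiency, fix $v_0$. In an analytic frame, $F_v(t)$ is jointly holomorphic for $v$ in a complex neighborhood of $v_0$ and $t$ in a small disk in the strip $0<\im t<R$. For real $v$ it is holomorphic in the whole strip, with bounded Cayley transform. By Siciak's theorem on separately analytic functions \cite{Si}, it is then jointly real analytic for real $v$ near $v_0$ and all $t$ in the strip. So $P(i)$ is a real-analytic distribution on $T^RM$, and it is transverse to its conjugate because $\im F_v>0$. The arguments of \cite[Thms.\ 3.6 and 3.8]{HK}, which do not use compactness, show that it is integrable and adapted.
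\end{proof}

For the rest of this section we rescale the metric so that $k=1$ and $R\geq\pi/2$. The map $s=\tanh t$ takes $0<\im t<\pi/2$ conformally onto the upper half-plane.

A \emph{Pick function} is a holomorphic function on the upper half-plane with nonnegative imaginary part. We use two consequences of the Nevanlinna representation and the Stieltjes inversion formula \cite{Do}. A Pick function $G$ that is real analytic and real near $0$, with $G(0)=0$, has the form
\begin{equation}\label{eq:nev}
G(s)=\int\frac{s}{1-\lambda s}\,d\nu(\lambda)
\end{equation}
for a compactly supported positive measure $\nu$. Moreover, $G$ continues analytically along $[0,s_0]$ if and only if $\supp\nu\subset(-\infty,1/s_0)$.

\begin{lemma}\label{lem:pick}
Write $A_x(p)=-I+p\otimes p+B(p)$. For each unit vector $v$ there is a compactly supported measure $m_v$, whose values are nonnegative operators on $v^\perp$, such that for $sv\in\Omega_x$ and $s=\tanh t$,
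\begin{align}
B(sv)&=\int\frac{s^2}{1-\lambda s}\,dm_v(\lambda),\label{eq:B}\\
\sinh^2t\,(Y^TY)^{-1}&=I+\int\frac{s^2}{(1-\lambda s)^2}\,dm_v(\lambda).\label{eq:Y}
\end{align}
Its total mass is $\frac13(K_v(0)+I)$. If $Q$ is positive definite, then $\tr(QB(sv))\to+\infty$ as $t$ increases to a first conjugate time.
\end{lemma}

\begin{proof}
The Hessian at $x$ of the distance to $\exp_x(tv)$, measured along the given geodesic, is $-F_v(t)$ on $v^\perp$ and zero on $v$. So $A_x(sv)$ equals $sF_v(t)$ on $v^\perp$ and $s^2-1$ on $v$. Thus $B(sv)v=0$, and on $v^\perp$ we have
\[
B(sv)/s=F_v(t)+1/s .
\]
By Proposition \ref{prop:criterion}, $\langle F_v\xi,\xi\rangle$ is a Pick function of $s$. Adding $|\xi|^2/s$ removes the point mass at $s=0$ from its Nevanlinna measure. By \eqref{eq:F}, what remains is a Pick function vanishing at $0$. Now \eqref{eq:nev} and polarization give \eqref{eq:B}, and \eqref{eq:F} gives the total mass. Differentiating $B(sv)/s$ gives \eqref{eq:Y}. Finally, near a conjugate time $t_0$ we have $\tr F_v'\geq\|Y^{-1}\|^2\geq C^{-1}(t_0-t)^{-2}$, which proves the last claim.
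\end{proof}

In particular $\sec\geq-1$, which is the bound of Lempert and Sz\H{o}ke.

\subsection{From rays to convex hulls}

\begin{lemma}[Extension]\label{lem:hull}
Let $u$ be real analytic near $0\in\R^n$, and suppose that $s\mapsto s\,u(sv)$ extends to a Pick function for each unit vector $v$. Let $D$ be an open set containing $0$ such that $s\mapsto u(sp)$ continues analytically along $[0,1]$ for each $p\in D$. Then the same is true for each $p$ in the convex hull of $D$.
\end{lemma}

\begin{proof}
By \eqref{eq:nev} and scaling, for each $p\in\R^n$ there is a compactly supported positive measure $\nu_p$ with $u(sp)=\int(1-\lambda s)^{-1}d\nu_p$ for small $s$. Continuation along $[0,1]$ is equivalent to $\supp\nu_p\subset(-\infty,1)$.

Let $u=\sum u_j$ be the expansion in homogeneous polynomials, so that $u_j(p)=\int\lambda^jd\nu_p$. The function $\Psi=\sum u_j/j!$ is entire of exponential type on $\C^n$, and
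\[
\Psi(\zeta p)=\int e^{\zeta\lambda}\,d\nu_p(\lambda)\qquad(\zeta\in\C,\ p\in\R^n).
\]
In particular $|\Psi|\leq u(0)$ on $i\R^n$. By the Paley--Wiener--Schwartz theorem \cite[Ch.\ VII]{Sch}, $\Psi(z)=\langle S,e^{z\cdot\xi}\rangle$ for a compactly supported distribution $S$ on $\R^n$. Comparing Laplace transforms shows that $\nu_p$ is the push-forward of $S$ under $\xi\mapsto p\cdot\xi$.

The next step is the moment argument from the local support theorem for the Radon transform \cite{St}. Let $\chi$ be a smooth function vanishing on $(-\infty,1]$. Then $\langle S,\chi(p\cdot\xi)\rangle=0$ for all $p$ in the open set $D$. Differentiate in $p$. Since the iterated primitives of $\chi$ can also be taken to vanish on $(-\infty,1]$, we obtain
\[
\langle S,\xi^\beta\chi(p\cdot\xi)\rangle=0\qquad(p\in D)
\]
for every multi-index $\beta$. Polynomials are dense in $C^\infty(\R^n)$, so $\chi(p\cdot\xi)S=0$. Hence $p\cdot\xi\leq1$ for all $p\in D$ and $\xi\in\supp S$.

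This inequality persists for $p$ in the convex hull of $D$, and it is strict there because the convex hull is open. So $\supp\nu_p\subset(-\infty,1)$ for such $p$.
\end{proof}

\begin{proposition}\label{prop:B}
The set $\Omega_x$ is convex, and $p\mapsto\langle B(p)\xi,\xi\rangle$ is convex on it for every $\xi$.
\end{proposition}

\begin{proof}
Fix a positive definite $Q$ and put $q(p)=\tr(QB(p))$. Let $a$ be an affine function with $a(0)>0$. We claim that
\[
D_a=\{p\in\Omega_x:q(p)<a(p)\}
\]
is convex. By \eqref{eq:B}, the function $(q(sv)-a(sv))/s$ is a nonconstant Pick function. It increases with $s>0$ as long as $sv\in\Omega_x$, so $D_a$ is star-shaped. Its negative reciprocal is $s\,u(sv)$, where $u=1/(a-q)$, and is again a Pick function. Thus Lemma \ref{lem:hull} applies to $u$ and $D_a$.

Suppose that a point $p$ of the convex hull lies outside $D_a$. We have $|p|<1$, and $q\to+\infty$ at a first conjugate point. So $a-q$ has a first zero on the segment $[0,p]$, and this zero lies in $\Omega_x$. It is a pole of $u(sp)$, contradicting the lemma. The claim follows.

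Taking $a$ constant and letting it increase shows that $\Omega_x$ is convex. If $p_0,p_1\in\Omega_x$ are linearly independent, choose $a$ with $a(0)=1$ and $a(p_i)=q(p_i)+\epsilon$. The claim gives $q<a$ on $[p_0,p_1]$. Letting $\epsilon\to0$ gives the convexity inequality for $q$ on this segment, and dependent pairs follow by continuity. Finally, let $Q\to\xi\otimes\xi$.
\end{proof}

Since $(p\cdot\xi)^2$ is convex, this proves Point 2 of Theorem \ref{thm:convex}.

\subsection{Crossing the cut locus}

The computation below is the one by which Kim and McCann \cite{KM1} derive Loeper's maximum principle. The convexity of the sets $\Omega_y$ allows us to use it globally.

\begin{lemma}\label{lem:global}
Let $\kappa\geq0$, and suppose that $p\mapsto\langle A_y(p)\xi,\xi\rangle$ has Hessian at least $\kappa|\xi|^2I$ on $\Omega_y$, for all $y$ and $\xi$. Let $p(\tau)$ be an affine path in $\Omega_x$ and let $y(\tau)=E_xp(\tau)$. At $y=y(0)$, let $q_0$ describe the reversed geodesic from $y$ to $x$, and let $q_1\in\bar I_y$ satisfy $E_yq_1=x'$. Then for each $\epsilon>0$, the function $\psi_{x'}(p(\tau))$ is touched from below at $\tau=0$ by a smooth function whose second derivative there is at least
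\[
\tfrac\kappa2\,|q_1-q_0|^2\,|\dot y(0)|^2-\epsilon .
\]
\end{lemma}

\begin{proof}
A geodesic segment is free of points conjugate to its initial point exactly when its index form is positive definite. This condition is invariant under reversal, so $q_0\in\Omega_y$.

Suppose first that $q_1\in\Omega_y$. Then $q_\sigma=(1-\sigma)q_0+\sigma q_1$ lies in $\Omega_y$ for $0\leq\sigma\leq1$. It determines a point $x_\sigma=E_yq_\sigma$ and a branch $\tilde c_\sigma$ near $(x_\sigma,y)$. Put
\[
h(\sigma)=\partial_\tau^2\big|_{\tau=0}\,\tilde c_\sigma(x_\sigma,y(\tau))
=-\langle A_y(q_\sigma)\dot y,\dot y\rangle-\langle q_\sigma,\nabla_\tau\dot y\rangle .
\]
The last term is affine in $\sigma$, so $h''\leq-\kappa|q_1-q_0|^2|\dot y|^2$. Also $\nabla_x\tilde c_0(x,y(\tau))=-p(\tau)$ is affine in $\tau$, so $h'(0)=0$. Therefore
\[
h(1)\leq h(0)-\tfrac\kappa2|q_1-q_0|^2|\dot y|^2 .
\]
Now $\tilde c_0(x,y(\tau))=\ell(p(\tau))$, while $\tilde c_1(x',y(\tau))\geq c(x',y(\tau))$ with equality at $\tau=0$. The difference $\ell(p(\tau))-\tilde c_1(x',y(\tau))$ is the required function.

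If $q_1\notin\Omega_y$, we use Calabi's trick. Move $x'$ a distance $\delta$ toward $y$ along the given minimizing geodesic, and let $d_\delta(\tau)$ be the distance from the new point to $y(\tau)$. Write $L=\log\cosh$. The first case bounds $(L\circ d_\delta)''(0)$ from above. The function $L(\delta+d_\delta)$ touches $c(x',y(\tau))$ from above. Its second derivative at $0$ is
\[
\frac{L'(\delta+d_\delta)}{L'(d_\delta)}\Bigl((L\circ d_\delta)''-L''(d_\delta)\,d_\delta'^{\,2}\Bigr)+L''(\delta+d_\delta)\,d_\delta'^{\,2}.
\]
As $\delta\to0$, the fraction tends to $1$ and $d_\delta'$ stays bounded. So this derivative obeys the same upper bound, up to an error tending to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Point 3 follows from Lemma \ref{lem:global} with $\kappa=0$. Taking $x'=x$, we see that $\bar I_x\cap\Omega_x$ is the zero set of the nonnegative convex function $\psi_x$, and hence is convex. The set $I_x$ is the increasing union of the convex sets $(1-\epsilon)(\bar I_x\cap\Omega_x)$. The remaining assertions were proved in Proposition \ref{prop:B}.
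\end{proof}

\subsection{Strict convexity}

\begin{proposition}\label{prop:strict}
Suppose that $M$ is compact and $R>\pi/2$.
\begin{enumerate}
\item The hypothesis of Lemma \ref{lem:global} holds with some $\kappa>0$.
\item The open segment between two distinct points of $\bar I_x$ lies in $\Omega_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The functions $F_v$ form a normal family on $0<\im t<R$ and depend continuously on $v$ for small $t$. By Vitali's theorem they depend continuously on $v$ throughout the strip. So there is $\beta>0$ with $\im F_v(\sigma+i\pi/2)\geq\pi\beta I$ for all $v$ and all $|\sigma|\leq1$. On this line $1/s=\tanh\sigma$. By Stieltjes inversion, $dm_v\geq\beta I\,d\lambda$ on $|\lambda|\leq\tanh1$.

For small $\delta>0$, define
\[
w(s^2)=\beta\int_{-\delta}^{\delta}\frac{d\lambda}{1-\lambda s},\qquad
\tilde B(p)=B(p)-w(|p|^2)\bigl(|p|^2I-p\otimes p\bigr).
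\]
Then $\tilde B$ is analytic on $\Omega_x$, has a representation \eqref{eq:B} with a nonnegative measure, and blows up at conjugate points as $B$ does. The proof of Proposition \ref{prop:B} shows that $\tilde B$ is convex. For a unit vector $\xi$,
\[
\langle(A_x-\tilde B)\xi,\xi\rangle=-1+(p\cdot\xi)^2+w(|p|^2)\bigl(|p|^2-(p\cdot\xi)^2\bigr).
\]
We have $w(|p|^2)=2\beta\delta\,(1+O(\delta^2))$ in $C^2$ on the unit ball. So for small $\delta$ this function has Hessian at least $2\beta\delta I$.

(2) Choose $k_0<1$ with $k_0\geq\pi/2R$ and $k_0>0$. Let $t(p)\in(0,\infty]$ be the first conjugate time in the direction of $p$, and put
\[
N_0(p)=|p|\coth(k_0t(p)),\qquad N_1(p)=|p|\coth t(p).
\]
These are the gauge functions of $\Omega_x$ for the parameters $k_0$ and $1$. By Theorem \ref{thm:convex}, $N_0$ is subadditive.

Define $h$ on $[1,\infty)$ by $h(z)=\coth t$, where $z=\coth k_0t$. Then
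\[
h'(z)=\frac{\sinh^2k_0t}{k_0\sinh^2t},\qquad
h(z)-zh'(z)=\frac{\sinh2t-k_0^{-1}\sinh2k_0t}{2\sinh^2t}>0 .
\]
The first expression is positive and decreases with $t$, so $h$ is increasing and convex. Consequently $H(z,z')=z'h(z/z')$ is subadditive on $z\geq z'>0$, increasing in $z$, and strictly increasing in $z'$. We have $N_1(p)=H(N_0(p),|p|)$. Hence
\[
N_1(p+p')<N_1(p)+N_1(p')\quad\text{whenever}\quad|p+p'|<|p|+|p'| .
\]
Since $N_1\leq1$ on $\bar I_x$, this proves (2) unless the two points lie on one ray from the origin. In that case the claim is clear.
\end{proof}

\section{Optimal transport}\label{sec:transport}

We now prove Theorem \ref{thm:transport}, following the scheme of Loeper \cite{Lo1}. If the optimal plan sent two nearby points far apart, strict convexity would force a small ball to be sent onto a tube of too large a volume. The extra difficulty here is that $E_x$ degenerates at conjugate points.

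We again take $k=1$, so that $R(M)>\pi/2$ and $c$ is $1$-Lipschitz in each variable. The letter $C$ denotes large constants depending only on $M$ and $\Lambda$.

\begin{lemma}\label{lem:gain}
There is $N\geq1$, depending only on $M$, with the following property. Let $p_0,p_1\in\bar I_x$ be distinct, and put $P=|p_1-p_0|$ and $p_\tau=(1-\tau)p_0+\tau p_1$. Then for $\frac38\leq\tau\leq\frac58$ and all $x'\in M$,
\begin{gather}
|\det dE_x(p_\tau)|\geq P^N/C,\label{eq:jac}\\
\psi_{x'}(p_\tau)\leq(1-\tau)\psi_{x'}(p_0)+\tau\psi_{x'}(p_1)-\gamma\,d(x,x')^2,\label{eq:gain}
\end{gather}
where $\gamma=P^{2N+2}/C$.
\end{lemma}

\begin{proof}
The set of all $(x,p_0,p_1,\tau)$ with $p_i\in\bar I_x$ and $\frac14\leq\tau\leq\frac34$ is compact and subanalytic. On it, $|\det dE_x(p_\tau)|$ is continuous and subanalytic. By Proposition \ref{prop:strict}(2), it vanishes only where $P=0$. The \L ojasiewicz inequality \cite[Thm.\ 6.4]{BM} gives \eqref{eq:jac} for $\frac14\leq\tau\leq\frac34$.

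All the vectors in question have length at most $\tanh(\operatorname{diam}M)$, and on such vectors the maps $E_y$ are uniformly bounded in $C^2$. Hence $y(\tau)=E_xp_\tau$ has speed at least $P^{N+1}/C$ on $[\frac14,\frac34]$. In the notation of Lemma \ref{lem:global}, we also have $|q_1-q_0|\geq d(x,x')/C$. So the convex function $\psi_{x'}(p_\tau)$ has second derivative at least $P^{2N+2}d(x,x')^2/C$ on $[\frac14,\frac34]$, in the sense of support functions. This gives \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transport}]
By Kantorovich duality \cite[Thm.\ 5.10]{Vi}, there are functions $u,u^*$ with
\[
u(x)=\max_y\bigl(-c(x,y)-u^*(y)\bigr),\qquad u^*(y)=\max_x\bigl(-c(x,y)-u(x)\bigr),
\]
such that every optimal plan is supported on
\[
\Gamma=\{(x,y):u(x)+u^*(y)+c(x,y)=0\}.
\]
Both functions are $1$-Lipschitz. Each $x$ occurs in $\Gamma$, and $(x,y)\in\Gamma$ exactly when $x$ minimizes $u+c(\cdot,y)$.

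Suppose that $(x,y)\in\Gamma$ and that $u^*$ is differentiable at $y$. If $q\in\bar I_y$ and $E_yq=x$, then $c(x,\cdot)$ is touched from above at $y$ by a smooth function with gradient $-q$. So $\nabla u^*(y)=q$, and $x$ is determined by $y$. For a closed ball $U$, let $\Gamma(U)$ be the set of $y$ with $(x,y)\in\Gamma$ for some $x\in U$. The points of $\Gamma(U)$ at which $u^*$ is differentiable receive mass only from $U$. By Rademacher's theorem, therefore,
\begin{equation}\label{eq:mass}
\vol\Gamma(U)\leq\Lambda\mu_0(U)\leq\Lambda^2\vol U .
\end{equation}

Now let $(x,y_0),(x_1,y_1)\in\Gamma$, and let $r$ be any positive number with $r\geq d(x,x_1)$. Choose $p_i\in\bar I_x$ with $E_xp_i=y_i$, and suppose that $P=|p_1-p_0|>0$. We have $u(x)+u^*(y_i)+c(x,y_i)\leq2r$. Consequently, for all $x'$,
\[
\psi_{x'}(p_i)=c(x,y_i)-c(x',y_i)\leq u(x')-u(x)+2r .
\]
Put $\delta=\sqrt{r\gamma}$ and $b=\tanh(\inj M)$, and consider the set
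\[
\Sigma=\{(1-\delta)p_\tau+\delta p'':\tfrac38\leq\tau\leq\tfrac58,\ |p''|<b\}.
\]
We may assume that $\delta\leq P^N/C_1$ for a large constant $C_1$. Otherwise $r\geq1/C$, and the estimate \eqref{eq:holder} below is trivial. Then $\delta\leq\frac12$, and $\Sigma\subset I_x$ by convexity, so $E_x$ is injective on $\Sigma$. By \eqref{eq:jac}, its Jacobian there is at least $P^N/C$. Thus
\begin{equation}\label{eq:tube}
\vol E_x(\Sigma)\geq P^{N+1}\delta^{n-1}/C .
\end{equation}

Let $p=(1-\delta)p_\tau+\delta p''\in\Sigma$ and $y=E_xp$, and abbreviate $d=d(x,x')$. We have $\psi_{x'}(p'')\leq d$ and $|u(x')-u(x)|\leq d$. Convexity of $\psi_{x'}$ and \eqref{eq:gain} give
\[
c(x,y)-c(x',y)=\psi_{x'}(p)\leq u(x')-u(x)+2r+2\delta d-\tfrac12\gamma d^2 .
\]
So every minimizer $x'$ of $u+c(\cdot,y)$ satisfies $\frac12\gamma d^2\leq2r+2\delta d$, and hence $d\leq6\sqrt{r/\gamma}$. This shows that $E_x(\Sigma)\subset\Gamma(U)$, where $U$ is the closed ball of that radius about $x$. By \eqref{eq:mass} and \eqref{eq:tube},
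\[
P^{N+1}(r\gamma)^{(n-1)/2}\leq C(r/\gamma)^{n/2}.
\]
Substituting the value of $\gamma$, we conclude that
\begin{equation}\label{eq:holder}
P\leq Cr^\alpha,\qquad\alpha=\frac1{4n(N+1)}.
\end{equation}

Taking $x_1=x$ and letting $r\to0$ shows that $\Gamma$ is the graph of a map $T$, and that the minimizing geodesic from $x$ to $Tx$ is unique. In particular the optimal plan is unique. Since $d(y_0,y_1)\leq CP$, the estimate \eqref{eq:holder} is the H\"older bound. The last assertion follows by exchanging $\mu_0$ and $\mu_1$.
\end{proof}

\section{The radius of the tube}\label{sec:radius}

In normal coordinates at $x$, the metric at $tv$ is $1$ on $v$ and $Y^TY/t^2$ on $v^\perp$. This gives the first assertion of Theorem \ref{thm:radius} at once. If $\rho<\inf_M\rho(x)$, the Schwarz lemma shows that $\|g(tv)^{-1}-I\|\leq|t|^2/\rho^2$ for complex $|t|<\rho$. By \eqref{eq:F}, the function $F_v+I/t$ is holomorphic on this disk, is real on the real axis, and has derivative of norm at most $\rho^{-2}$. Hence
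\[
\im F_v(t)\geq(\im t)\bigl(|t|^{-2}-\rho^{-2}\bigr)I>0
\]
on the upper half-disk. Moving the base point along the geodesic changes $F_v$ by a real symplectic fractional linear map, which preserves this positivity. So Proposition \ref{prop:criterion} applies with $R=\rho$.

We turn to the second assertion. The idea is that a point at which the volume of balls is nearly stationary lies well inside its convex injectivity domain, and is therefore a regular point. Any volume deficit at such a point must grow when the scale is doubled, and this cannot happen too often.

Call the given point $x_0$, and rescale so that the given radius is $\pi/2$. Then Section \ref{sec:convex} applies with $k=1$, and $\sec\geq-1$. Constants now depend only on $n$ and $V$. Put $j(v,t)=\det Y(t)/\sinh^{n-1}t$. Let $a(x,t)$ be the average of $j(v,t)$ over unit vectors $v\in T_xM$, where we count $j$ as zero from the cut time on. By the Bishop--Gromov inequality, $j\leq1$ before the cut time and $a$ is nonincreasing in $t$. Moreover, there is a constant $t_0\in(0,\frac12]$ such that
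\begin{equation}\label{eq:noncollapse}
\vol B(x,r)\geq r^n/C,\qquad a(x,r)\geq1/C\qquad(x\in B(x_0,1),\ r\leq t_0).
\end{equation}

\begin{lemma}\label{lem:regular}
Let $x\in B(x_0,1)$ and $r\leq t_0$, and suppose that $\inj(x)\geq r$. Then $\rho(x)\geq r/C$, and $a(x,\epsilon r)\geq1-C\epsilon^2$ for $\epsilon\leq1/C$.
\end{lemma}

\begin{proof}
Let $b=\tanh r$. Each $m_v$ is supported in $[-1/b,1/b]$. At $s=b/2$, formula \eqref{eq:Y} gives
\[
j(v,t)^{-2}\geq1+\tfrac19b^2\tr m_v(\R).
\]
By \eqref{eq:noncollapse}, $j\geq1/C$ on a set of directions of measure at least $1/C$. On that set $\tr m_v(\R)\leq C/r^2$. But $\tr m_v(\R)=\frac13(\operatorname{Ric}(v,v)+n-1)$ is the restriction of a quadratic form to the sphere. So the same bound holds, with a larger $C$, for all $v$.

It follows that the integral in \eqref{eq:Y} has norm at most $C\epsilon^2$ for complex $|t|\leq\epsilon r$, when $\epsilon$ is small. This proves the estimate for $a$. It also shows that $t\mapsto g(tv)$ is holomorphic and bounded by $2$ on a disk of radius $r/C$. So the homogeneous Taylor term $g_i$ of degree $i$ is bounded by $(C/r)^i$ on the real unit sphere, for each $i\geq1$. By polarization, $\|g_i(z)\|\leq(2eC|z|/r)^i$ on $\C^n$. Summing over $i$ gives $\rho(x)\geq r/C$.
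\end{proof}

Define a smoothed volume ratio by
\[
\Theta_r(x)=\frac1{N_r}\int_M\Bigl(1-\frac{d(x,y)}r\Bigr)_+dy=\int_0^ra(x,t)\,d\omega_r(t),
\]
where $N_r$ is the value of the first integral in hyperbolic space. Here $\omega_r$ is the probability measure with density proportional to $(1-t/r)_+\sinh^{n-1}t$. We have $0\leq\Theta_r\leq1$. By dominated convergence, $\Theta_r$ is differentiable, with
\begin{equation}\label{eq:grad}
\nabla\Theta_r(x)=\frac1{rN_r}\int_{B(x,r)}v(y)\,dy,
\end{equation}
where $v(y)$ is the initial direction of the minimizing geodesic from $x$ to $y$.

\begin{lemma}\label{lem:drop}
There are constants $\delta,\eta,\eta'>0$ such that the following hold for $x\in B(x_0,1)$ and $r\leq t_0$.
\begin{enumerate}
\item If $\inj(x)\leq r/4$, then $\Theta_r(x)\leq1-2\delta$.
\item If $\Theta_r(x)\leq1-2\delta$ and $|\nabla\Theta_r(x)|\leq\eta/r$, then $\Theta_{2r}(x)\leq\Theta_r(x)-\eta'$.
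\end{enumerate}
\end{lemma}

\begin{proof}
(1) The convex set $I_x$ omits a point of norm $\tanh(r/4)$, so it lies in a half-space $\{p\cdot e\leq\tanh(r/4)\}$ with $|e|=1$. Hence a definite fraction of all directions has cut time at most $r/2$. This gives $\delta$.

(2) Fix a unit vector $e$. Since $j\leq1$, the points of $B(x,r)$ with $|v(y)\cdot e|\leq\beta$ have volume at most $C\beta r^n$. By \eqref{eq:noncollapse}, it follows that $\int_{B(x,r)}|v(y)\cdot e|\,dy\geq r^n/C$. If $\eta$ is small, \eqref{eq:grad} then gives
\[
\int_{B(x,r)}(v(y)\cdot e)_+\,dy\geq r^n/C .
\]
The points with $0<d(x,y)\,v(y)\cdot e\leq\beta r$ also have volume at most $C\beta r^n$. So $I_x$ contains a point $p$ with $p\cdot e\geq r/C$. This holds for every $e$, and $I_x$ is convex, so $\inj(x)\geq r/C$.

By Lemma \ref{lem:regular}, there is a constant $\epsilon\leq\frac14$ with $a(x,\epsilon r)\geq1-\delta$. On the other hand, $a(x,r)\leq\Theta_r(x)\leq1-2\delta$. Put $W(t)=(\omega_r-\omega_{2r})([0,t])$. Integration by parts gives
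\[
\Theta_r(x)-\Theta_{2r}(x)=\int_0^{2r}W\,(-da).
\]
The density of $\omega_r-\omega_{2r}$ changes sign once, from positive to negative. So $W\geq0$, and the minimum of $W$ on $[\epsilon r,r]$ is attained at an endpoint. We have $W(r)=\omega_{2r}((r,2r])\geq1/C$. Since $N_{2r}\geq2^nN_r$, we also have $W(\epsilon r)\geq\epsilon^n/C$. The positive measure $-da$ gives mass at least $\delta$ to $[\epsilon r,r]$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radius}]
Choose an integer $J>1/\eta'$, and put $r_i=2^{i-J}\min(\eta,t_0)$ for $0\leq i\leq J$. Suppose that $\inj(x_0)\leq r_0/4$, so that $\Theta_{r_0}(x_0)\leq1-2\delta$. Given $x_i$, with $i<J$, let $x_{i+1}$ minimize the proper function
\[
\Theta_{r_i}+\frac\eta{r_i}\,d(\cdot,x_i).
\]
Then
\[
d(x_{i+1},x_i)\leq r_i/\eta,\qquad
\Theta_{r_i}(x_{i+1})\leq\Theta_{r_i}(x_i),\qquad
|\nabla\Theta_{r_i}(x_{i+1})|\leq\eta/r_i .
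\]
By the first inequality, all these points lie in $B(x_0,1)$. By Lemma \ref{lem:drop}(2) and induction, $\Theta_{r_i}(x_i)\leq1-2\delta-i\eta'$. For $i=J$ the right side is negative, which is impossible. So $\inj(x_0)>r_0/4$, and Lemma \ref{lem:regular} gives $\rho(x_0)\geq1/C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
Consider a sequence $M_i$ in the family of Point 1. The lower curvature bound and the Bishop--Gromov inequality give a uniform lower bound on the volumes of all balls of radius $\min(R,1)$. Theorem \ref{thm:radius} then gives a uniform lower bound on $\rho$. By the Cheeger--Gromov compactness theorem \cite{Pe}, a subsequence converges smoothly to a compact Riemannian manifold $M$, and $M_i$ is diffeomorphic to $M$ for large $i$. We may assume that $R(M_i)$ converges in $[R,\infty]$.

By Montel's theorem, the limit metric is analytic in normal coordinates at each point. The transition maps are isometries between analytic metrics, so these charts form an analytic atlas. Along converging unit vectors, the functions $F_v$ of the $M_i$ converge on a fixed punctured disk about $0$. By Vitali's theorem they converge on $0<\im t<\lim R(M_i)$. The limit has positive definite imaginary part near $t=0$, and hence everywhere in this strip, by the minimum principle. Proposition \ref{prop:criterion} gives $R(M)\geq\lim R(M_i)$, which proves Point 1.

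Point 2 follows by applying this argument to a sequence of counterexamples with $R(M_i)\to\infty$. For Point 3, let $r\to\infty$ in Theorem \ref{thm:radius}. We get $\rho(x)=\infty$, so $\exp_x$ is a diffeomorphism and $g$ extends to a bounded entire function on $\C^n$. It is therefore constant.
\end{proof}

\end{document}
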